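\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\fib}{Fib}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
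\newtheorem{prps}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmpl}[theorem]{Example}
\numberwithin{equation}{section}

\title[Universality of nc cyclic quotient stacks]{The universality of noncommutative cyclic quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth and proper DG category over an algebraically closed field of characteristic $0$ is an admissible subcategory of $\E^{\ZZ/15}$, for some action of $\ZZ/15$ on some DG category $\E$ with a full exceptional collection. Thus every smooth and proper noncommutative scheme is geometric up to a finite group quotient, and the noncommutative fixed loci of such actions contain all noncommutative Chow motives with rational coefficients. The key step is the construction of a phantom category whose quotient by $\ZZ/15$ contains an exceptional object.
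\end{abstract}

\maketitle

\section{Introduction}

This paper determines which DG categories occur inside noncommutative quotient stacks. It turns out that all smooth and proper ones do, even if we only allow quotients of the simplest categories by one small cyclic group.

We begin with the commutative picture. Let $k$ be an algebraically closed field of characteristic $0$. If a finite group $G$ acts on a smooth projective variety $X$, then by \cite{Bar} the Hochschild homology of $[X/G]$ is assembled from that of the fixed loci $X^g$. If $G$ acts on a DG category $\A$, the quotient stack is replaced by the equivariant category $\A^G$, and by \cite{Nor}
\begin{equation}
\label{eqn-sectors}
\HH_\bullet(\A^G)\simeq\Bigl(\bigoplus_{g\in G}\HH_\bullet(\A;g)\Bigr)_G .
\end{equation}
Anno, Baranovsky and Logvinenko \cite{ABL} pose the problem of interpreting the twisted sectors $\HH_\bullet(\A;g)$ in terms of fixed loci. They solve it for the permutation action of $S_n$ on $\A^{\otimes n}$, where the fixed loci are smaller tensor powers of $\A$.

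In general a twisted sector need not come from a smooth and proper category, see Example \ref{exmpl-elliptic}. However, for cyclic $G$ there is always a \emph{fixed locus motive} $\Fix(\A)$. It is the summand of the rational noncommutative motive $U(\A^G)_\QQ$ which accounts for the sectors of the generators of $G$, see Definition \ref{defn-fix}. For an action on a variety it is a sum of copies of the motive of $X^G$ \cite{TVdB}. One might hope that it is a simple object whenever $\A$ is. Our main result shows that it can contain anything.

\begin{theorem}[see Theorem \ref{theorem-main}]
\label{theorem-intro-main}
Let $\B$ be a smooth and proper DG category and let $G=\ZZ/15$. There exist a smooth and proper DG category $\E$ with a full exceptional collection, an action of $G$ on $\E$, and a fully faithful functor
\[
\B\hookrightarrow\E^G
\]
with admissible image. This functor makes $U(\B)_\QQ$ a direct summand of $\Fix(\E)$.
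\end{theorem}

A category with a full exceptional collection is glued from points. So all of smooth and proper noncommutative geometry is obtained from a point in three steps: glue, take the quotient by $\ZZ/15$, and pass to a semiorthogonal component.

A DG category is called \emph{geometric} if it is an admissible subcategory of the derived category of a smooth projective variety. Orlov asked whether all smooth and proper DG categories are geometric \cite[Question 4.4]{Orl}, and proved that those with a full exceptional collection are \cite[Theorem 5.8]{Orl}. Further positive results cover projective Deligne--Mumford stacks \cite{BLS} and connective DG algebras \cite{RS}. Theorem \ref{theorem-intro-main} gives a positive answer, with no hypothesis on $\B$, to the version of this question in which one finite group quotient is allowed.

Perry \cite{Per} proved that many finite group quotients of derived categories of varieties are geometric. Theorem \ref{theorem-intro-main} shows that for actions on arbitrary geometric categories this problem is equivalent to Orlov's question. The same applies to other general questions on smooth and proper categories.

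\begin{cor}[see Corollary \ref{cor-reduction}]
Each of the following properties holds for all smooth and proper DG categories if and only if it is preserved by quotients by $\ZZ/3$ and $\ZZ/5$: being geometric, having no negative $K$-theory, and, for $k=\mathbb{C}$, satisfying the lattice conjecture of \cite{Bl}.
\end{cor}

The proof goes through phantoms. By a \emph{phantom} we mean a smooth and proper DG category whose integral noncommutative motive is zero. The main theorem of \cite{ABL} implies that the positive symmetric powers of a phantom have no Hochschild homology. Other quotients behave very differently, and this is our second main result.

\begin{theorem}[see Theorem \ref{theorem-phantom}]
\label{theorem-intro-phantom}
There exists a phantom $\cP$ with an action of $G=\ZZ/15$ such that $\cP^G$ contains an exceptional object.
\end{theorem}

Given $\cP$, any $\B$ embeds into $(\B\otimes\cP)^G$. The category $\B\otimes\cP$ is again a phantom, and we show that any phantom with a finite group action embeds equivariantly into a category with a full exceptional collection. The group does not preserve this collection. Both this step and the construction of $\cP$ use the following tool.

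\begin{theorem}[see Theorem \ref{theorem-surgery}]
\label{theorem-intro-surgery}
Let $P\colon\A\to\cC$ be a functor between smooth and proper DG categories, with left adjoint $L$. Suppose that $LP$ and $\id_\A$ have the same class in $K_0$. Then $\A$ embeds fully faithfully into a gluing $\langle\cC,\N\rangle$. Here $\N$ can be chosen to be a phantom, or alternatively to have a full exceptional collection.
\end{theorem}

Several ingredients are due to others. Gorchinskiy and Orlov \cite{GO} constructed phantoms by tensoring two categories whose motives are torsion of coprime orders. We apply their idea to the Beauville surface and to a surface from the list of Bauer and Catanese \cite{BC}. Exceptional collections of maximal length on these were found by Galkin and Shinder \cite{GS} and by Lee \cite{Lee}, and we reprove what we need of them. Our observation is that the orthogonal complements keep a symmetry with a non-zero twisted sector. Exceptional objects created by gluing appear, for curves, in the work of Alexeev and Kuznetsov \cite{AK}. Finally, there is an analogy with operator algebras, where Barlak and Szab\'o \cite{BS} reduced the UCT problem to finite cyclic crossed products of the Cuntz algebra $\cO_2$.

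We do not answer Orlov's original question here. We also do not know whether the order $15$ is minimal.

Section \ref{section-preliminaries} fixes our conventions. Theorem \ref{theorem-intro-surgery} is proved in Section \ref{section-surgery} and Theorem \ref{theorem-intro-phantom} in Section \ref{section-phantom}. In Section \ref{section-main} we combine the two to obtain Theorem \ref{theorem-intro-main}.

\section{Preliminaries}
\label{section-preliminaries}

\subsection{Smooth and proper categories}

From now on, a \emph{category} is a smooth and proper DG category over $k$. We consider it up to Morita equivalence and identify it with the $k$-linear stable $\infty$-category of its perfect modules. Functors are exact and $k$-linear. We write $\Hom$ for morphism complexes and $\chi(x,y)$ for the Euler characteristic of $\Hom(x,y)$. Fibres, cones, pushouts and fibre products are taken in the homotopy sense.

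We use the following standard facts, cf.~\cite{TV,Orl}. There is an equivalence $\Fun(\A,\B)\simeq\A^{\mathrm{op}}\otimes\B$, so $\Fun(\A,\B)$ is split generated by the functors $\Hom(a,-)\otimes b$. Every functor has a left and a right adjoint. In particular, every fully faithful functor has admissible image. Admissible subcategories and tensor products of smooth and proper categories are smooth and proper.

\subsection{Gluing}

We write $\langle\A,\B\rangle$ for a category with a semiorthogonal decomposition into $\A$ and $\B$, where $\Hom(\B,\A)=0$.

Let $F\colon\A\to\cC$ and $F'\colon\B\to\cC$ be functors. The \emph{comma category} $(F\downarrow F')$ has as objects the triples $(a,b,\mu\colon Fa\to F'b)$, and
\begin{equation}
\label{eqn-comma}
\Hom\bigl((a,b,\mu),(a',b',\mu')\bigr)=\Hom(a,a')\times_{\Hom(Fa,F'b')}\Hom(b,b').
\end{equation}
A functor into it is a pair of functors $P,P'$ into $\A,\B$ together with a natural transformation $FP\to F'P'$. The comma category is smooth and proper. The objects $(a,0,0)$ and $(0,b,0)$ give it a decomposition $\langle\A,\B\rangle$. Conversely, any category $\langle\A,\B\rangle$ can be written as $(F\downarrow\id_\B)$ for some $F\colon\A\to\B$, and also as $(\id_\A\downarrow F')$ for some $F'\colon\B\to\A$. See \cite[\S4]{KL} and \cite[\S3]{Orl}.

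\begin{defn}
A \emph{gluing class} is a class $\fC$ of categories which has a non-zero member and which contains every category $\langle\A,\B\rangle$ with $\A,\B\in\fC$.
\end{defn}

For example, the categories with a full exceptional collection form a gluing class.

\subsection{Group actions}

Let $G$ be a finite group. A \emph{$G$-category} is a category $\A$ with a homotopy coherent action of $G$, and $\A^G$ is its category of equivariant objects. One can always choose a DG model on which the action is strict, and then $\A^G$ is Morita equivalent to the category $\A\rtimes G$ used in \cite{ABL}.

The morphisms in $\A^G$ are the $G$-invariants of those in $\A$. So $\A^G$ is proper, and an equivariant fully faithful functor $\A\to\A'$ induces a fully faithful functor $\A^G\to\A'^G$. The category $\A^G$ is also smooth, as its diagonal bimodule is a summand of the one induced from the diagonal of $\A$. If $G$ acts trivially on $\B$, then $(\B\otimes\A)^G\simeq\B\otimes\A^G$. If $F$ and $F'$ are equivariant, then $(F\downarrow F')$ is a $G$-category. Since limits commute with limits,
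\begin{equation}
\label{eqn-comma-invariants}
(F\downarrow F')^G\simeq(F^G\downarrow F'^G).
\end{equation}

\begin{lemma}
\label{lemma-lifting}
Let $\A$ be a $G$-category and let $\cC=\langle\A^G,\N\rangle$ be a category. Let $G$ act trivially on $\N$. Then there exist a $G$-category $\A'=\langle\A,\N\rangle$ and a fully faithful functor $\cC\to\A'^G$.
\end{lemma}
\begin{proof}
Write $\cC=(\id\downarrow\Phi)$ with $\Phi\colon\N\to\A^G$. The functor $\Phi$ corresponds to an equivariant functor $\Phi_0\colon\N\to\A$. We have $\Phi=\Phi_0^G\circ\tau$, where $\tau\colon\N\to\N^G$ is the trivial linearisation. Put $\A'=(\id_\A\downarrow\Phi_0)$. As $\tau$ is fully faithful, \eqref{eqn-comma} and \eqref{eqn-comma-invariants} show that $(x,y,\mu)\mapsto(x,\tau y,\mu)$ is a fully faithful functor $\cC\to\A'^G$.
\end{proof}

\subsection{Motives and phantoms}

Let $R$ be a commutative ring. The category of \emph{noncommutative Chow motives} with coefficients in $R$ is the idempotent completion of the category with an object $U(\A)_R$ for each $\A$, and with morphism groups $K_0(\Fun(\A,\B))\otimes R$, see \cite{Tab}. The functor $U$ respects tensor products and turns semiorthogonal decompositions into direct sums. The unit $\mathbf{1}=U(\Perf k)_R$ has endomorphism ring $R$. For $R\subset k$, Hochschild homology is an $R$-linear functor on motives.

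\begin{defn}
A category $\A$ is a \emph{phantom} if $U(\A)_\ZZ=0$, that is, if $[\id_\A]=0$ in $K_0(\Fun(\A,\A))$.
\end{defn}

Geometric categories with this property are called universal phantoms in \cite{GO}. A gluing of two phantoms is a phantom, and so is the tensor product of a phantom with any category. Any functor out of a phantom has class $0$. Non-zero phantoms exist, by \cite{GO} or by \S\ref{section-construction} below, so phantoms form a gluing class.

\begin{defn}
\label{defn-fix}
Let $G$ be a finite cyclic group and let $\A$ be a $G$-category. The representation ring $R(G)$ acts on $U(\A^G)_\QQ$ by tensor product. Let $e\in R(G)\otimes\QQ$ be the idempotent whose character is $1$ on the generators of $G$ and $0$ elsewhere. Define
\[
\Fix(\A):=e\cdot U(\A^G)_\QQ .
\]
\end{defn}

Representations act on the sectors in \eqref{eqn-sectors} through their characters \cite{Nor}. So the Hochschild homology of $\Fix(\A)$ is the sum of the sectors of the generators. The next example explains why we work with a motive. It is not used in the proofs.

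\begin{exmpl}
\label{exmpl-elliptic}
Let $\mu_3$ act on an elliptic curve $C$ by complex multiplication and let $\A=D^b([C/\mu_3])$. The character group $G$ of $\mu_3$ acts on $\A$, and $\A^G\simeq D^b(C)$ \cite{El}. The decomposition \eqref{eqn-sectors} is that of $\HH_\bullet(C)$ into $\mu_3$-eigenspaces. Its two twisted sectors are therefore one-dimensional, in degrees $1$ and $-1$. Neither is the Hochschild homology of a smooth and proper category, since for these $\dim\HH_i=\dim\HH_{-i}$ \cite{Shk}.
\end{exmpl}

\section{From $K$-theory to fully faithful functors}
\label{section-surgery}

In this section we turn an identity in $K_0$ into a fully faithful functor. We first turn it into a retraction, and then turn the retraction into an embedding.

\subsection{Factorisation of functors}

We use Thomason's theorem \cite[Theorem 2.1]{Tho}. Let $\mathcal{V}$ be a strictly full triangulated subcategory of an essentially small triangulated category $\mathcal{W}$. Suppose it is \emph{dense}, meaning that each object of $\mathcal{W}$ is a summand of an object of $\mathcal{V}$. Then an object of $\mathcal{W}$ lies in $\mathcal{V}$ if and only if its class lies in the image of $K_0(\mathcal{V})\to K_0(\mathcal{W})$.

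\begin{lemma}
\label{lemma-factor}
Let $\fC$ be a gluing class. Any functor $F\colon\A\to\B$ with $[F]=0$ in $K_0(\Fun(\A,\B))$ factors through a member of $\fC$.
\end{lemma}
\begin{proof}
Let $\mathcal{V}\subset\Fun(\A,\B)$ be the full subcategory of functors which factor, up to isomorphism, through a member of $\fC$. By Thomason's theorem it suffices to show that $\mathcal{V}$ is triangulated and dense.

It is closed under shifts. Let $\theta\colon Q_1P_1\to Q_2P_2$ be a morphism, where $P_i\colon\A\to\N_i$ and $Q_i\colon\N_i\to\B$ with $\N_i\in\fC$. Then $\cone(\theta)$ is the composition
\begin{equation}
\label{eqn-cone}
\A\xrightarrow{\;(P_1,P_2,\theta)\;}(Q_1\downarrow Q_2)\xrightarrow{\;(x,y,\mu)\mapsto\cone(\mu)\;}\B .
\end{equation}
The middle category lies in $\fC$, so $\mathcal{V}$ is triangulated.

Let $x$ be a non-zero object of some $\N\in\fC$. For any $a\in\A$ and $b\in\B$, the composition of $\Hom(a,-)\otimes x\colon\A\to\N$ with $\Hom(x,-)\otimes b\colon\N\to\B$ has $\Hom(a,-)\otimes b$ as a summand. These functors split generate $\Fun(\A,\B)$, so $\mathcal{V}$ is dense.
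\end{proof}

\subsection{Retractions}

Let $P\colon\A\to\cC$ and $Q\colon\cC\to\A$ be functors with an isomorphism $QP\simeq\id_\A$. Let $S$ be the right adjoint of $Q$, and let $\nu\colon P\to S$ be adjoint to this isomorphism. Then for all $a,b\in\A$ we have an isomorphism
\begin{equation}
\label{eqn-nu}
\Hom(a,b)\xrightarrow{\;\sim\;}\Hom(Pa,Sb),\qquad f\mapsto Sf\circ\nu_a=\nu_b\circ Pf .
\end{equation}

\begin{lemma}
\label{lemma-retract}
If $\fib(\nu)\colon\A\to\cC$ factors through a category $\N$, then $\A$ embeds fully faithfully into a category of the form $\langle\cC,\N\rangle$.
\end{lemma}
\begin{proof}
Write $\fib(\nu)=JI$ with $I\colon\A\to\N$ and $J\colon\N\to\cC$. Let $I'$ be the right adjoint of $I$, with unit $\eta$ and counit $\epsilon$. Define $\Phi\colon\N\to\cC$ as the pushout of
\[
J\xleftarrow{\;J\epsilon\;}JII'\longrightarrow PI'.
\]
It comes with a morphism of cofibre sequences from $JII'\to PI'\to SI'$ to $J\to\Phi\to SI'$. Precompose all these functors with $I$, and then precede this morphism by the one induced by $\eta$. We obtain a morphism of cofibre sequences
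\[
\begin{tikzcd}
JI\ar{r}\ar{d} & P\ar{r}{\nu}\ar{d}{\mu} & S\ar{d}{S\eta}\\
JI\ar{r} & \Phi I\ar{r} & SI'I.
\end{tikzcd}
\]
The left vertical arrow is $J\epsilon I\circ JI\eta$, which is the identity. Hence the right square is cartesian.

Consider the functor $\tilde P=(P,I,\mu)$ from $\A$ to $(\id_\cC\downarrow\Phi)=\langle\cC,\N\rangle$. For $a,b\in\A$ we have a diagram
\[
\begin{tikzcd}
\Hom(\tilde Pa,\tilde Pb)\ar{r}\ar{d} & \Hom(Pa,Pb)\ar{r}\ar{d} & \Hom(Pa,Sb)\ar{d}\\
\Hom(Ia,Ib)\ar{r} & \Hom(Pa,\Phi Ib)\ar{r} & \Hom(Pa,SI'Ib).
\end{tikzcd}
\]
Its left square is cartesian by \eqref{eqn-comma}, and its right square is cartesian by the above. The bottom row sends $h$ to $S(I'h\circ\eta_a)\circ\nu_a$. This is the adjunction isomorphism $\Hom(Ia,Ib)\simeq\Hom(a,I'Ib)$ followed by \eqref{eqn-nu}. So the bottom row composes to an isomorphism, and therefore so does the top row.

The map $\tilde P\colon\Hom(a,b)\to\Hom(\tilde Pa,\tilde Pb)$ followed by the top row is the isomorphism \eqref{eqn-nu}. Thus $\tilde P$ is fully faithful.
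\end{proof}

\subsection{The embedding theorem}

\begin{theorem}
\label{theorem-surgery}
Let $\fC$ be a gluing class. Let $P\colon\A\to\cC$ be a functor with left adjoint $L$, such that $[LP]=[\id_\A]$ in $K_0(\Fun(\A,\A))$. Then $\A$ embeds fully faithfully into a category $\langle\cC,\N\rangle$ with $\N\in\fC$.
\end{theorem}
\begin{proof}
The fibre of the counit $\epsilon\colon LP\to\id_\A$ has class $0$. By Lemma \ref{lemma-factor} there is a cofibre sequence
\[
Q_1P_1\xrightarrow{\;\theta\;}LP\xrightarrow{\;\epsilon\;}\id_\A
\]
with $P_1\colon\A\to\N_1$, $Q_1\colon\N_1\to\A$ and $\N_1\in\fC$. Let $\cC'=(Q_1\downarrow L)=\langle\N_1,\cC\rangle$. As in \eqref{eqn-cone}, define $P'=(P_1,P,\theta)\colon\A\to\cC'$ and define $Q'\colon\cC'\to\A$ by $Q'(x,c,\mu)=\cone(\mu)$. Then $Q'P'\simeq\id_\A$. Let $S$ be the right adjoint of $Q'$ and let $\nu\colon P'\to S$ be the induced map.

We claim that $\fib(\nu)$ takes values in $\N_1$. Let $c\in\cC$ and $a\in\A$, and view $c$ as the object $(0,c,0)$ of $\cC'$. Then
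\[
\Hom_{\cC'}(c,P'a)=\Hom_\cC(c,Pa),\qquad\Hom_{\cC'}(c,Sa)=\Hom_\A(Lc,a).
\]
The map between them induced by $\nu$ is given by applying $Q'$, so it is $f\mapsto\epsilon_a\circ Lf$. This is the adjunction isomorphism. Hence $\fib(\nu_a)\in\cC^\perp=\N_1$.

By Lemma \ref{lemma-retract}, $\A$ embeds into a category $\langle\cC',\N_1\rangle=\langle\N_1,\cC,\N_1\rangle$. After mutating the first component past $\cC$, this category takes the form $\langle\cC,\N\rangle$, where $\N$ is a gluing of two copies of $\N_1$. Thus $\N\in\fC$.
\end{proof}

We need two special cases.

\begin{cor}
\label{cor-two-cases}
\leavevmode
\begin{enumerate}
\item If a category $\cC$ has an object $Z$ with $\chi(Z,Z)=1$, then some category $\langle\cC,\N\rangle$ with $\N$ a phantom contains an exceptional object.
\item Every phantom embeds fully faithfully into a category with a full exceptional collection.
\end{enumerate}
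\end{cor}
\begin{proof}
For (1), take $\A=\Perf k$ and $P(k)=Z$, and let $\fC$ be the class of phantoms. The complex $LP(k)$ is dual to $\Hom(Z,Z)$, so it has class $1\in K_0(k)$. For (2), take $\cC=0$, and let $\fC$ be the class of categories with a full exceptional collection.
\end{proof}

\section{A phantom with a non-empty fixed locus}
\label{section-phantom}

In this section we construct for $p=3$ and $p=5$ a $\ZZ/p$-category $\cQ_p$. Its motive is killed by a power of $p$, while the Euler form of its quotient takes the value $1$. We then build $\cP$ from $\cQ_3\otimes\cQ_5$.

\subsection{Two surfaces}

Let $p\in\{3,5\}$ and $\Gamma=(\ZZ/p)^2$. We write $\Gamma$ and its character group additively, and fix a basis $a,b$ of the characters. We define two smooth curves $C,D$ with faithful $\Gamma$-actions, and equivariant line bundles $L_C,L_D$ on them.

\medskip
\noindent
\emph{The case $p=3$.} Both curves are
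\[
\{y_0^3z_0^3+y_0^3z_1^3+y_1^3z_0^3-y_1^3z_1^3=0\}\subset\PP^1\times\PP^1 .
\]
The coordinates $y_0,y_1,z_0,z_1$ have weights $0,a,0,b$ on $C$ and weights $0,a+b,0,a-b$ on $D$. Each curve has four non-free orbits, cut out by the four coordinates. Their stabilisers are $\ker a$ and $\ker b$ on $C$, and $\ker(a+b)$ and $\ker(a-b)$ on $D$, each occurring for two orbits. Let $L_C$ and $L_D$ be the restrictions of $\cO(2,-1)$.

\medskip
\noindent
\emph{The case $p=5$.} Both curves are the Fermat quintic $\{x_0^5+x_1^5+x_2^5=0\}\subset\PP^2$. Put $c=-a-b$. The coordinates have weights $a,b,c$ on $C$ and weights
\[
a'=2(b-c),\qquad b'=2(c-a),\qquad c'=2(a-b)
\]
on $D$. The characters $a,b,c,a',b',c'$ span the six distinct lines of $\mathbb{F}_5^2$. Each curve has three non-free orbits, cut out by the three coordinates. Their stabilisers on $C$ are $\ker a'$, $\ker b'$, $\ker c'$. Since $b'-c'=-a$, and cyclically, their stabilisers on $D$ are $\ker a$, $\ker b$, $\ker c$. Let $L_C$ and $L_D$ be the restrictions of $\cO(1)$.

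\medskip
In both cases the quotient of a curve by any one of its non-trivial stabilisers is a coordinate projection to $\PP^1$. So we have:
\begin{itemize}
\item[$(*)$] Each subgroup of $\Gamma$ of order $p$ has fixed points on exactly one of $C$ and $D$, and the quotient of that curve by it is $\PP^1$.
\end{itemize}
In particular, $C/\Gamma\simeq D/\Gamma\simeq\PP^1$, and the diagonal action of $\Gamma$ on $C\times D$ is free.

\begin{defn}
Let $X=(C\times D)/\Gamma$. Write $\cO_X(i,j)$ for the descent of $L_C^i\boxtimes L_D^j$ to $X$, and put
\[
(E_1,E_2,E_3,E_4):=\bigl(\cO_X,\ \cO_X(-1,0),\ \cO_X(0,-1),\ \cO_X(-1,-1)\bigr).
\]
\end{defn}

\begin{lemma}[cf.~\cite{GS,Lee}]
$(E_1,\dots,E_4)$ is an exceptional collection in $D^b(X)$.
\end{lemma}
\begin{proof}
We have $H^\bullet(\cO_X(i,j))=\bigl(H^\bullet(L_C^i)\otimes H^\bullet(L_D^j)\bigr)^\Gamma$. Neither $H^1(\cO_C)$ nor $H^1(\cO_D)$ has invariants. By $(*)$, no weight of one is the negative of a weight of the other. Hence $H^\bullet(\cO_X)=k$. It remains to show that $\cO_X(i,j)$ is acyclic for
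\[
(i,j)=(1,0),\ (0,1),\ (1,1),\ (-1,1).
\]

For $p=3$, the bundles $\cO(2,-1)$ and $\cO(-1,-4)$ on $\PP^1\times\PP^1$ are acyclic. Hence so are $L_C$ and $L_D$, and this settles all four cases.

For $p=5$, we have $\omega_C\simeq L_C^2$ equivariantly, because $a+b+c=0$. By Serre duality the weights are as follows:
\[
\begin{array}{l|l}
H^\bullet(\cO_C) & 0,\ a,\ b,\ c,\ -2a,\ -2b,\ -2c\\
H^\bullet(L_C) & \pm a,\ \pm b,\ \pm c\\
H^\bullet(L_C^{-1}) & 0,\ 2a,\ 2b,\ 2c,\ \pm(b-c),\ \pm(c-a),\ \pm(a-b).
\end{array}
\]
The same table with $a',b',c'$ holds for $D$. The first three cases follow since $a,b,c,a',b',c'$ span distinct lines. For the fourth, note that the weights $\pm2(b-c)$, $\pm2(c-a)$, $\pm2(a-b)$ of $H^\bullet(L_D)$ do not occur in the last row.
\end{proof}

Fix a non-zero $\gamma\in\Gamma$ which has fixed points on $C$. The automorphism $g[x,y]=[\gamma x,y]$ of $X$ generates a group $G_p\simeq\ZZ/p$. Each $E_r$ is $G_p$-equivariant, since $L_C^i\boxtimes L_D^j$ is $\Gamma\times\Gamma$-equivariant.

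\begin{defn}
Define the $G_p$-category $\cQ_p$ by $D^b(X)=\langle\cQ_p,E_1,\dots,E_4\rangle$.
\end{defn}

\subsection{The motive of $\cQ_p$}

\begin{prps}[cf.~\cite{GO}]
\label{prps-torsion}
The class $[\id_{\cQ_p}]$ is killed by a power of $p$.
\end{prps}
\begin{proof}
Let $R=\ZZ[1/p,\zeta_p]\subset k$, where $\zeta_p$ is a primitive $p$-th root of unity. As $R$ is free over $\ZZ[1/p]$, it suffices to show that $U(\cQ_p)_R=0$. We drop $R$ from the notation and write $U(Y)$ for $U(D^b(Y))$.

Let $\pi\colon C\times D\to X$ be the quotient map. The functor $\pi_*\pi^*$ is the tensor product with a vector bundle of rank $p^2$. The class of this bundle is invertible in $K_0(X)\otimes R$, as classes of rank $0$ are nilpotent. Also, $\pi^*$ is $\Gamma$-invariant. Therefore $U(X)$ is a direct summand of
\begin{equation}
\label{eqn-isotypic}
U(C\times D)^\Gamma=\bigoplus_\psi U(C)_\psi\otimes U(D)_{-\psi},
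\end{equation}
where $\psi$ runs over the characters of $\Gamma$ and the subscripts denote the isotypic summands.

Let $\psi\neq0$. By $(*)$, the quotient of one of the curves by $\ker\psi$ is $\PP^1$. Say it is $C$, the other case being symmetric. We claim that $U(C)_\psi=0$. This motive is the image of the idempotent
\[
e_\psi=p^{-2}\sum_{\delta\in\Gamma}\psi(\delta)^{-1}[\cO_{\mathrm{graph}(\delta)}]\in K_0(C\times C)\otimes R,
\]
where the values of $\psi$ are taken in $R^\times$. The sum of the graphs over a coset of $\ker\psi$ is the pullback of a divisor of bidegree $(1,1)$ on $\PP^1\times\PP^1$. So its class does not depend on the coset, and the image of $e_\psi$ in $\Pic(C\times C)\otimes R$ is zero. The rank of $e_\psi$ is also zero. On a smooth projective surface, the classes with zero rank and trivial determinant are generated by the classes of points. Hence $e_\psi$ is a linear combination of these. The convolution of two point classes on $C\times C$ is zero, because $\cO_x\otimes^{\mathbf{L}}\cO_y$ has Euler characteristic $0$ for all $x,y\in C$. Thus $e_\psi=e_\psi^2=0$.

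So \eqref{eqn-isotypic} reduces to $U(C)_0\otimes U(D)_0$. For the map $q\colon C\to[C/\Gamma]$ we have $q^*q_*\simeq\bigoplus_\delta\delta^*$. Hence $U(C)_0$ is a summand of $U([C/\Gamma])$. The stack $[C/\Gamma]$ is a weighted projective line, so it has a full exceptional collection \cite{GL}. The same applies to $D$. We conclude that $U(\cQ_p)$ is a summand of some $\mathbf{1}^{\oplus N}$, that is, the image of an idempotent matrix over $R$.

The rank of this matrix is $\dim\HH_\bullet(\cQ_p)$. But $\HH_\bullet(X)=\HH_\bullet(\cQ_p)\oplus k^4$ is a summand of $\HH_\bullet(C)^\Gamma\otimes\HH_\bullet(D)^\Gamma=k^4$. So the rank is $0$, and the matrix is zero.
\end{proof}

\subsection{The Euler form of the quotient}

\begin{lemma}
\label{lemma-fixed-points}
The automorphism $g$ has at least five isolated fixed points on $X$.
\end{lemma}
\begin{proof}
Take $x\in C$ and $y\in D$ with non-trivial stabilisers $\Gamma_x\neq\langle\gamma\rangle$ and $\Gamma_y$. By $(*)$ the lines $\Gamma_x$, $\Gamma_y$, $\langle\gamma\rangle$ are distinct. So $\gamma=\gamma_1+\gamma_2$ with non-zero $\gamma_1\in\Gamma_x$ and $\gamma_2\in\Gamma_y$. The automorphism $(\gamma_1,-\gamma_2)$ of $C\times D$ lifts $g$, fixes $(x,y)$, and acts non-trivially on both tangent lines. Hence $[x,y]$ is an isolated fixed point of $g$. Distinct pairs of orbits give distinct points. The number of such pairs is $2\cdot4$ for $p=3$ and $2\cdot3$ for $p=5$.
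\end{proof}

\begin{prps}
\label{prps-pairing}
There exist objects $Y,Y'\in\cQ_p^{G_p}$ with $\chi(Y,Y')=1$.
\end{prps}
\begin{proof}
Let $\Lambda=R(G_p)=\ZZ[t]/(t^p-1)$. For equivariant objects $M,M'$ on $X$ put
\[
\tilde\chi(M,M')=\sum_i(-1)^i[\Ext^i_X(M,M')]\in\Lambda .
\]
Its coefficients are the Euler pairings in $D^b(X)^{G_p}$ of $M$ with the twists of $M'$ by the characters of $G_p$.

Let $S_1,\dots,S_5$ be the structure sheaves of five isolated fixed points. By the Koszul resolution, the matrix $\Delta=(\tilde\chi(S_i,S_j))$ is diagonal with entries $(1-t^{u_i})(1-t^{v_i})$, where $u_i,v_i$ are prime to $p$. Each of these entries generates the ideal $(1-t)^2\Lambda$.

Consider the equivariant decomposition triangles $S'_j\to S_j\to Y_j$ with $S'_j\in\langle E_1,\dots,E_4\rangle$ and $Y_j\in\cQ_p$. The class of $S'_j$ is a $\Lambda$-linear combination of the four classes $[E_r]$. Since $\Hom(S'_i,Y_j)=0$, we get
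\[
\bigl(\tilde\chi(Y_i,Y_j)\bigr)=\bigl(\tilde\chi(S_i,Y_j)\bigr)=\Delta-AB
\]
for a $5\times4$ matrix $A$ and a $4\times5$ matrix $B$ over $\Lambda$.

Suppose that $\Delta-AB$ is divisible by a prime $\ell$, and work over $\bar\Lambda=\mathbb{F}_\ell[t]/(t^p-1)$. Then the image of $\Delta$ is contained in the image of $A$. As $\mathbb{F}_\ell[t]$ is a principal ideal domain, the image of $\Delta$ is generated by four elements. On the other hand, it is the direct sum of five copies of the cyclic module $(1-t)^2\bar\Lambda$, which is non-zero because $p>2$. This is a contradiction.

Let $K\subset K_0(\cQ_p^{G_p})$ be the subgroup generated by the twists of the $Y_j$. We have shown that the values of $\chi$ on $K$ have no common prime factor. By the Smith normal form, $\chi$ takes the value $1$ on a pair of elements of $K$. Every element of $K_0$ is the class of an object, and the assertion follows.
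\end{proof}

\subsection{Construction of $\cP$}
\label{section-construction}

\begin{theorem}
\label{theorem-phantom}
Let $G=\ZZ/15$. There exists a $G$-category $\cP$ such that
\begin{enumerate}
\item $\cP$ is a phantom,
\item $K_0(\cP^H)$ is a torsion group for every proper subgroup $H<G$,
\item $\cP^G$ contains an exceptional object.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $G=G_3\times G_5$ act on $\cP_0=\cQ_3\otimes\cQ_5$. The class of $\id_{\cP_0}$ is the external product of those of $\id_{\cQ_3}$ and $\id_{\cQ_5}$. By Proposition \ref{prps-torsion} it is killed by a power of $3$ and by a power of $5$. So $\cP_0$ is a phantom. The external products of the objects of Proposition \ref{prps-pairing} give $Y,Y'\in\cP_0^G$ with $\chi(Y,Y')=1$. In particular, $\cP_0\neq0$.

Choose $W\in\Perf k$ with Euler characteristic $\chi(Y,Y)+\chi(Y',Y')-1$, and put
\[
\cP_1=(\id_{\cP_0}\downarrow\id_{\cP_0}\otimes W)=\langle\cP_0,\cP_0\rangle .
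\]
This is a $G$-category. By \eqref{eqn-comma} and \eqref{eqn-comma-invariants}, the object $Z=(Y,Y',0)$ of $\cP_1^G$ satisfies
\[
\chi(Z,Z)=\chi(Y,Y)+\chi(Y',Y')-\chi(Y,Y'\otimes W)=1 .
\]
By Corollary \ref{cor-two-cases}(1), some category $\langle\cP_1^G,\N\rangle$ with $\N$ a phantom contains an exceptional object. By Lemma \ref{lemma-lifting}, it embeds into $\cP^G$ for a $G$-category
\[
\cP=\langle\cP_1,\N\rangle=\langle\cP_0,\cP_0,\N\rangle .
\]
This gives (3). As $\cP$ is glued from phantoms, we also have (1).

A proper subgroup $H$ lies in $G_5$ or in $G_3$. Accordingly, $\cP_0^H$ is $\cQ_3\otimes\cQ_5^H$ or $\cQ_3^H\otimes\cQ_5$. In either case the class of its identity functor is torsion, and hence so is its $K_0$. The category $\N^H=\N\otimes(\Perf k)^H$ is a phantom. Since $\cP^H=\langle\cP_0^H,\cP_0^H,\N^H\rangle$, we get (2).
\end{proof}

\section{Universality of cyclic quotients}
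\label{section-main}

\subsection{Equivariant embeddings of phantoms}

Corollary \ref{cor-two-cases}(2) embeds a phantom into a category with a full exceptional collection, but a group action need not extend along this embedding. We fix this by first making the phantom completely orthogonal to its complement.

\begin{prps}
\label{prps-completion}
Let $G$ be a finite group and let $\A$ be a $G$-category which is a phantom. There exist a $G$-category $\E$ with a full exceptional collection and an equivariant fully faithful functor $\A\to\E$.
\end{prps}
\begin{proof}
By Corollary \ref{cor-two-cases}(2) there is a category $\E_0=\langle\A,\A'\rangle$ with a full exceptional collection. Write $\E_0=(F\downarrow\id_{\A'})$ with $F\colon\A\to\A'$. We have $[F]=0$, as $\A$ is a phantom. By Lemma \ref{lemma-factor}, $F$ is a composition
\[
\A\xrightarrow{\;P\;}\E_1\xrightarrow{\;Q\;}\A',
\]
where $\E_1$ has a full exceptional collection.

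Let $\T$ be the iterated comma category whose objects are the tuples
\[
T=(a,\ x,\ a',\ \alpha\colon Pa\to x,\ \beta\colon Qx\to a'),\qquad a\in\A,\ x\in\E_1,\ a'\in\A'.
\]
Define $i,j\colon\E_1\to\T$ by $i(y)=(0,y,0,0,0)$ and $j(y)=(0,y,Qy,0,\mathrm{id})$. From \eqref{eqn-comma} we find
\[
\Hom(T,i(y))=\Hom(\cone(\alpha),y),\qquad\Hom(j(y),T)=\Hom(y,x).
\]
In particular, $i$ and $j$ are fully faithful.

The left orthogonal of $i(\E_1)$ consists of the tuples in which $\alpha$ is an isomorphism. It is equivalent to $(QP\downarrow\id_{\A'})=\E_0$. So $\T=\langle\E_1,\E_0\rangle$ has a full exceptional collection.

The right orthogonal of $j(\E_1)$ consists of the tuples with $x=0$. It is the direct sum $\A\oplus\A'$. So we also have $\T=\langle\A\oplus\A',\E_1\rangle$. Write accordingly $\T=(\id\downarrow\Psi)$ with $\Psi\colon\E_1\to\A\oplus\A'$.

Let $G$ act on $\A\oplus\A'$ by the given action on $\A$ and trivially on $\A'$. Let it act on $\bigoplus_{g\in G}\E_1$ by permuting the summands. By the universal property of induction, $\Psi$ extends to an equivariant functor
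\[
\tilde\Psi\colon\bigoplus_{g\in G}\E_1\to\A\oplus\A',\qquad(y_g)\mapsto\bigoplus_g g\Psi(y_g).
\]
Then $\E=(\id\downarrow\tilde\Psi)$ is a $G$-category into which $\A$ embeds equivariantly. Forgetting the action, we have $\E=\langle\T,\bigoplus_{g\neq1}\E_1\rangle$. Thus $\E$ has a full exceptional collection.
\end{proof}

\subsection{The main theorem}

\begin{theorem}
\label{theorem-main}
Let $\B$ be a smooth and proper DG category and let $G=\ZZ/15$. There exist a $G$-category $\E$ with a full exceptional collection and a fully faithful functor $\iota\colon\B\to\E^G$ with admissible image. The class $[\iota]$ identifies $U(\B)_\QQ$ with a direct summand of $\Fix(\E)$.
\end{theorem}
\begin{proof}
Let $\cP$ be as in Theorem \ref{theorem-phantom} and let $E\in\cP^G$ be an exceptional object. Let $G$ act trivially on $\B$. Then $\B\otimes\cP$ is a $G$-category and a phantom. By Proposition \ref{prps-completion} it embeds equivariantly into a $G$-category $\E$ with a full exceptional collection. Define $\iota$ as the composition
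\[
\B\xrightarrow{\;b\mapsto b\boxtimes E\;}\B\otimes\cP^G\simeq(\B\otimes\cP)^G\hookrightarrow\E^G .
\]
The first functor is fully faithful because $\Hom(E,E)\simeq k$. So $\iota$ is fully faithful and its image is admissible. In particular, $[\iota]$ is a split monomorphism of motives.

Let $e$ be the idempotent of Definition \ref{defn-fix}. It remains to show that $(1-e)[\iota]=0$. The character of $1-e$ takes rational values which depend only on the order of an element, and it vanishes on the generators. Hence $1-e$ is a rational combination of the permutation representations $k[G/H]$ with $H\neq G$. The object $E\otimes k[G/H]$ is induced from $\cP^H$. So its class is torsion, by Theorem \ref{theorem-phantom}(2). Therefore $(1-e)[E]=0$ in $K_0(\cP^G)\otimes\QQ$. The class $[\iota]$ is the image of $[E]$ under an $R(G)$-linear map $K_0(\cP^G)\to K_0(\Fun(\B,\E^G))$, and the assertion follows.
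\end{proof}

The embedding statement holds just as well for any finite group $G'$ with an element of order $15$, for instance for $S_n$ with $n\geq8$. Indeed, the $G'$-category induced from $\E$ is a direct sum of copies of $\E$, and its equivariant category is $\E^G$.

\subsection{Reduction to cyclic quotients}

\begin{cor}
\label{cor-reduction}
Consider a property of smooth and proper DG categories which holds for those with a full exceptional collection and which passes to admissible subcategories. The following are equivalent:
\begin{enumerate}
\item Every smooth and proper DG category has this property.
\item For $p=3$ and $p=5$, the property passes from any $\ZZ/p$-category $\A$ to $\A^{\ZZ/p}$.
\item For every $\ZZ/15$-category $\E$ with a full exceptional collection, $\E^{\ZZ/15}$ has this property.
\end{enumerate}
This applies to being geometric, to the vanishing of $K_i$ for all $i<0$, and, for $k=\mathbb{C}$, to the lattice conjecture.
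\end{cor}
\begin{proof}
Clearly (1) implies (2). Next, (2) implies (3) because $\E^{\ZZ/15}\simeq(\E^{\ZZ/3})^{\ZZ/5}$. Finally, (3) implies (1) by Theorem \ref{theorem-main}.

Categories with a full exceptional collection are geometric by \cite[Theorem 5.8]{Orl}, and admissible subcategories of geometric categories are geometric. The lattice conjecture \cite{Bl} says that the Chern character $K^{\mathrm{top}}(\A)\otimes\mathbb{C}\to\mathrm{HP}(\A)$ is an equivalence. So it and the condition on negative $K$-theory each assert the vanishing of an additive invariant which vanishes on $\Perf k$. Such a property satisfies both hypotheses.
\end{proof}

\end{document}
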